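\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cW}{\mathcal W}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Complex coordinates for pseudoholomorphic sections]{Complex coordinates for pseudoholomorphic functions and sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

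\begin{abstract}
We show that every point of a smooth almost complex manifold has smooth complex coordinates in which all germs of pseudoholomorphic functions at that point are holomorphic. Any finite set of pseudoholomorphic sections of vector bundles likewise becomes holomorphic in suitable coordinates and frames. There is no assumption on the dimension or on the Nijenhuis tensor. It follows that zero loci of pseudoholomorphic sections and singularity subsets of pseudoholomorphic maps are locally diffeomorphic to complex analytic sets. The main step is an analogue of Oka's coherence theorem for almost complex manifolds. As a further application, we remove the constant rank assumption from the elliptic case of Nirenberg's complex Frobenius theorem.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
An almost complex manifold has pseudoholomorphic functions, bundles and sections, but it has pseudoholomorphic coordinates only when it is integrable \cite{NN}. Zhang \cite{Z} began a systematic study of the sets which such objects cut out, under the name of the ``mapping out'' viewpoint. He proved that on a closed almost complex $4$-manifold, the zero locus of a nontrivial pseudoholomorphic section of a line bundle supports a $J$-holomorphic curve. He proved the same for the singularity subset of a somewhere immersed pseudoholomorphic map between two such manifolds. These results underlie the theory of Kodaira dimension developed in \cite{CZ}. The main obstacle pointed out in \cite{Z} is the lack of complex coordinates. In this paper we show that, for functions and sections, suitable coordinates do exist.

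We first fix the terminology. All objects are of class $C^\infty$, and $\A$ is the sheaf of smooth complex valued functions on an almost complex manifold $(M^{2n},J)$. A \emph{connection} on an $\A$-module is a family of additive operators $\nabla_L$, depending $\A$-linearly on the vector field $L$ of type $(0,1)$, with $\nabla_L(fs)=(Lf)s+f\nabla_Ls$. No condition is put on the curvature. A complex vector bundle with a connection is a \emph{pseudoholomorphic bundle}, and a section is pseudoholomorphic if all $\nabla_L$ kill it. This agrees with the description by bundle almost complex structures used in \cite{Z, CZ}. An ideal of $\A$, or a submodule of the sections of such a bundle, is \emph{stable} if it is locally finitely generated and preserved by all $\nabla_L$.

There are many non-integrable examples. Take a holomorphic map $h$ on an open subset of $\C^n$ and holomorphic vector fields $V_a$ with $V_ah=0$. For small smooth functions $\varphi_{ja}$, the fields $\p/\p\bar\zeta_j+\sum_a\varphi_{ja}V_a$ span the $(0,1)$-bundle of an almost complex structure, and $h$ is pseudoholomorphic for it. Since the $\varphi_{ja}$ are arbitrary, the Nijenhuis tensor can be very irregular. The singularities of $h$, however, are the usual ones.

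\begin{question}\label{Q}
Can a pseudoholomorphic function or section have a singularity which no holomorphic one has?
\end{question}

Our main result says that it cannot, even up to diffeomorphism.

\begin{theorem}\label{main}
Let $E_1,\dots,E_m$ be pseudoholomorphic bundles over an almost complex manifold $(M,J)$. Let $\tau_1,\dots,\tau_l$ be pseudoholomorphic functions, or pseudoholomorphic sections of tensor products of the $E_i$ and their duals. Then near any point there are smooth complex coordinates $\zeta_1,\dots,\zeta_n$ and smooth frames of the $E_i$ in which all components of $\tau_1,\dots,\tau_l$ are holomorphic functions of $\zeta$.
\end{theorem}

The coordinates themselves are not pseudoholomorphic in general. The theorem shows in particular that every germ of a pseudoholomorphic map into a complex manifold is a holomorphic germ composed with a diffeomorphism. For functions, one chart serves for all germs.

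\begin{theorem}\label{functions}
Near any $p\in M$ there are smooth complex coordinates $\zeta$ and finitely many holomorphic vector fields $V_a$ in these coordinates with the following property. A germ at $p$ is $J$-holomorphic if and only if it is a holomorphic function of $\zeta$ killed by all $V_a$.
\end{theorem}

Theorem \ref{main} identifies the local structure of the loci studied in Sections 4 and 5 of \cite{Z}, in every dimension.

\begin{cor}\label{loci}
Let $Z$ be one of the following sets.
\begin{enumerate}
\item The zero locus of a pseudoholomorphic section of a bundle of any rank, or of a stable ideal.
\item The set where the differential of a pseudoholomorphic map between two almost complex manifolds has rank at most $r$.
\item The preimage of a set as in (1) under a pseudoholomorphic map.
\end{enumerate}
Then near each point an ambient diffeomorphism takes $Z$ to a complex analytic set. Moreover, $Z$ has a canonical Whitney stratification whose strata are almost complex submanifolds. In particular, $Z$ is triangulable.
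\end{cor}

Let us compare this with earlier work. When the Lie algebra generated by $T^{0,1}M$ spans a subbundle, Theorem \ref{functions} follows from Nirenberg's complex Frobenius theorem \cite{Ni}; see Mushkarov \cite{Mu} for the study of pseudoholomorphic functions along these lines. A constant rank assumption excludes the singular points, which are our subject. For real analytic data, Theorem \ref{main} is obtained by complexifying and flowing along $(0,1)$-fields. For smooth data that argument gives only formal coordinates and formal series, which may diverge and which say nothing about nearby points. When $J$ is integrable, Weinkove \cite{We} and Pali \cite{Pa} showed that $\db$-invariant sheaves of smooth sections come from analytic sheaves under suitable finiteness conditions. Pali assumes a finite free resolution. Gong and Rosay \cite{GR} proved, again for integrable $J$, that scalar solutions of $|\db f|\le C|f|$ have analytic zero sets. In a neighbouring field, Bailey \cite{Ba} proved that generalized complex structures are locally products of symplectic and holomorphic Poisson ones.

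The proof of Theorem \ref{main} has two parts. The infinitesimal changes of coordinates and frames which kill the $\tau_i$ form a module $\cL$ that contains the operators $\nabla_L$. We need to find an integrable Cauchy--Riemann operator inside $\cL$. In Section \ref{integration} we do this when $\cL$ has a finite free resolution, using the Lie $\infty$-algebroids of Laurent-Gengoux, Lavau and Strobl \cite{LLS}.

The harder part is to produce the resolution. The ring of smooth germs is not Noetherian, and the relations among finitely many smooth functions are usually not finitely generated. The following analogue of Oka's theorem shows that the Cauchy--Riemann equation rules out this behaviour, without any integrability. We say that a section lies \emph{formally} in a submodule at a point if its Taylor series there is a combination, with formal coefficients, of Taylor series of elements of the submodule.

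\begin{theorem}\label{coherence}
Let $G:E\to E'$ be a pseudoholomorphic bundle map over an almost complex manifold.
\begin{enumerate}
\item A local section of $E'$ which lies formally in $\im G$ at every point lies in the sheaf $\im G$.
\item The sheaf $\ker G$ is locally finitely generated over $\A$.
\end{enumerate}
\end{theorem}

We prove this in Section \ref{coh} by a double induction. In Section \ref{blowups} we attach to the minors of $G$ an almost complex submanifold $C$ and a weighted blowup along $C$ which simplifies them. This adapts the construction of Abramovich, Temkin and W{\l}odarczyk \cite{ATW} and McQuillan \cite{McQ}. Taylor expansions along $C$ are then controlled by Theorem \ref{main} in lower dimension, and what is flat along $C$ is controlled on the blowup. Our treatment of flat functions follows ideas of Malgrange \cite{Ma} and Tougeron \cite{To}.

The applications are proved in Section \ref{app}. One of them does not mention an almost complex structure at all.

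\begin{theorem}\label{frobenius}
Let $\cL$ be a locally finitely generated module of smooth complex vector fields on a manifold of dimension $2n$. Suppose that $\cL$ is closed under brackets and that $\cL+\bar\cL$ spans every complexified tangent space. Then near any point there are smooth complex coordinates $\zeta$ in which $\cL$ is generated by $\p/\p\bar\zeta_1,\dots,\p/\p\bar\zeta_n$ and finitely many holomorphic vector fields.
\end{theorem}

For a subbundle this is due to Nirenberg \cite{Ni}, and for a subbundle of rank $n$ it is the Newlander--Nirenberg theorem.

\subsection{Scope and some further directions}
The philosophy of \cite{Z} predicts that statements which hold both under transversality and in complex geometry have pseudoholomorphic versions. For functions and sections, Theorem \ref{main} turns the local part of this prediction into a rule: any property of holomorphic germs that is invariant under smooth changes of coordinates and frames holds for pseudoholomorphic germs. Milnor fibrations and {\L}ojasiewicz inequalities are examples.

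We do not settle Question 1.1 of \cite{Z} for arbitrary submanifolds. Corollary \ref{loci} describes the intersection of two almost complex submanifolds of any dimensions, provided that one of them is locally the zero locus of a stable ideal. A general almost complex submanifold is defined by functions satisfying $\db s=As+B\bar s$, and our argument does not apply when the term $B\bar s$ cannot be removed. It would be interesting to know whether the zero set of such an $s$ is still diffeomorphic to an analytic set.

\section{Weighted blowups of stable ideals}\label{blowups}
We write $\hat\A_p$ for the ring of Taylor series at $p$. A function is \emph{flat} on a set if its Taylor series vanishes at each point of the set, and an ideal is flat if all its elements are. Complex coordinates $y$ centered at $p$ are \emph{adapted} if $dy$ is complex linear at $p$. Then $T^{0,1}M$ has the frame
\begin{equation}\label{frame}
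L_j=\frac{\p}{\p\bar y_j}+\sum_b\mu_j^b\frac{\p}{\p y_b},\qquad \mu_j^b(p)=0 .
\end{equation}

Besides Borel's theorem on prescribing Taylor expansions along a submanifold, we use two classical facts. First, the ring of smooth germs on $\C^n$ is faithfully flat over the ring of holomorphic germs \cite{Ma}. Second, if a smooth vector valued germ $f$ is flat on a submanifold $C$, then
\begin{equation}\label{tougeron}
f=\varphi f',\qquad \varphi,f'\text{ smooth and flat on }C,\qquad \varphi>0\text{ off }C,
\end{equation}
see \cite[V.2.4]{To}. If $f$ lies formally in a submodule at every point, then so does $f'$.

We start with two preparatory lemmas.

\begin{lemma}\label{UC}
If a smooth map $h$ into $\C^m$ satisfies $|\db_Jh|\le \mathrm{const}\cdot|h|$ and is flat at $p$, then $h$ vanishes near $p$.
\end{lemma}
\begin{proof}
Small $J$-holomorphic disks through $p$ cover a neighborhood of $p$ \cite{NW}. On each of them $h$ vanishes by the Carleman similarity principle \cite[Section 2.3]{MS}.
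\end{proof}

\begin{lemma}\label{division}
Suppose the ideal $(\Delta)$ is stable and not flat at $p$. If $f$ is formally divisible by $\Delta$ at every point near $p$, then $f/\Delta$ is smooth near $p$.
\end{lemma}
\begin{proof}
Let $d$ be the order of $\Delta$ at $p$. Since $L_j\Delta\in(\Delta)$, the leading Taylor polynomial of $\Delta$ is holomorphic in adapted coordinates. Hence we can choose smooth coordinates $(z,s)\in\C\times\mathbb R^{2n-2}$ such that all maps $z\mapsto(z,s)$ are $J$-holomorphic and $\Delta(\cdot,0)$ has order $d$; see \cite{NW} or \cite[Lemma 3.10]{Z}. After multiplying by a smooth unit, obtained from the Cauchy transform in $z$, we may assume that $\Delta$ is holomorphic in $z$. On a fixed small disk, $\Delta(\cdot,s)$ is then a product of $d$ factors $z-a$ and a unit with uniform bounds.

If a smooth function of $z$ is formally divisible by $z-a$ at $a$, Taylor's formula shows that the quotient is smooth. Its $C^m$ norm is bounded by the $C^{m+2}$ norm of the function, uniformly in $a$. Now every derivative of $f/\Delta$ on $\{\Delta\ne0\}$ has the form $f_1/\Delta^m$, where $f_1$ is smooth and formally divisible by $\Delta^m$ everywhere. On the disks these quotients are uniformly bounded in $C^1$. By the Arzel\`a--Ascoli theorem, all derivatives of $f/\Delta$ therefore extend continuously. Finally, along lines in an open cone of real directions the $d$-th derivative of $\Delta$ does not vanish, so the zeros of $\Delta$ on these lines are isolated. Hence the extension is smooth.
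\end{proof}

\subsection{The center}
Let $I$ be a finitely generated ideal of smooth functions near $p$. A \emph{weighting} at $p$ is a system of $2n$ formal coordinates for $\hat\A_p$ with weights $v_1\ge\dots\ge v_{2n}\ge0$. The order of a series is the least weight of its monomials. The weighting \emph{dominates} $I$ if all elements of $I$ have order at least $1$.

Let $x_1,\dots,x_k$ be functions with independent differentials at $p$, not necessarily vanishing there, and let $w_1\ge\dots\ge w_k>0$. A complex vector field has \emph{level} $j\le k$ if it kills $x_1,\dots,x_{j-1}$. A \emph{word} is a function $V_1\cdots V_mf$ with $f\in I$ and $V_a$ of level $j_a$. Its \emph{weight} is $1-\sum_aw_{j_a}$. We call $x_1,\dots,x_k$ a \emph{contact sequence} if each $x_i$ is a word of weight $w_i$ in fields of levels at most $i$. Sequences of weights are compared lexicographically.

\begin{lemma}\label{key}
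If $I$ has a contact sequence with weights $w$ and is dominated at $p$ by a weighting with weights $v$, then $(v_1,\dots,v_k)\ge(w_1,\dots,w_k)$. Equality forces $x_1(p)=\dots=x_k(p)=0$.
\end{lemma}
\begin{proof}
Assume $(v_1,\dots,v_k)\le w$. We show by induction that $v_i=w_i$, that $x_i(p)=0$, and that $x_1,\dots,x_i$ can be used as the first $i$ formal coordinates without changing the order function. Suppose this holds below $i$, so that $v_i\le w_i$. A field of level $j\le i$ kills the first $j-1$ coordinates, so it lowers orders by at most $v_j\le w_j$. Thus $\ord x_i\ge w_i>0$, and $x_i(p)=0$. By independence, $x_i$ has a nonzero linear term in some coordinate of index $l\ge i$. Hence $w_i\le\ord x_i\le v_l\le v_i\le w_i$. All these numbers are equal, and $x_i$ can replace that coordinate.
\end{proof}

Let $\cR_q$ be the ideal generated by products of words of total weight at least $q$, with $\cR_q=\A$ for $q\le0$. A field of level $j$ maps $\cR_q$ into $\cR_{q-w_j}$.

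\begin{lemma}\label{inv}
If $I$ is stable and $x_1,\dots,x_k$ is a contact sequence, then $L\cR_q\subset\cR_q$ for every field $L$ of type $(0,1)$. In particular, $Lx_i\in\cR_{w_i}$.
\end{lemma}
\begin{proof}
We show by induction on $i$ that $L$ maps a word of weight $q$ in fields of levels at most $i$ into $\cR_q$. Choose fields $\p_l$ with $\p_lx_m=\delta_{lm}$, so that $\p_l$ has level $l$. If $V$ has level $j\le i$, then
\[
[L,V]=V'-\sum_{l<j}V(Lx_l)\,\p_l
\]
with $V'$ of level $j$. By induction $V(Lx_l)\in\cR_{w_l-w_j}$ for $l<j$. So $[L,V]$ maps each $\cR_q$ into $\cR_{q-w_j}$. Now commute $L$ through the word and use $LI\subset I$.
\end{proof}

\begin{prop}\label{center}
Let $I$ be a stable ideal which vanishes at $p$ but is not flat there. Then there are adapted coordinates $y=(x,u)\in\C^k\times\C^{n-k}$, $k\ge1$, and weights $1\ge w_1\ge\dots\ge w_k>0$ such that:
\begin{enumerate}
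\item $x_1,\dots,x_k$ is a contact sequence with weights $w$.
\item Near $p$ we have $I\subset\cF_1$ and $L_jx_i\in\cF_{w_i}$. Here $\cF_q$ consists of the functions whose Taylor expansion along $C=\{x=0\}$ contains only monomials $x^\alpha\bar x^\gamma$ with $\alpha\cdot w\ge q$.
\item $w_i=(1-\sum_{l<i}\beta_lw_l)/m$ for some integers $\beta_l\ge0$ and $m\ge1$ depending on $i$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: the coordinates.} Suppose we have adapted coordinates $y$ whose first $i-1$ members form a contact sequence with weights $w_1,\dots,w_{i-1}$. Let $W(s)$ be the weighting which gives them these weights and gives weight $s$ to all other $y_b$ and to all $\bar y_b$. Suppose that $W(w_{i-1})$ dominates $I$. For $i=1$ this holds with $w_0=1$.

Let $s\ge0$ be least such that $W(s)$ dominates $I$. If $s=0$ we stop and put $k=i-1$; then $k\geq1$ because $I$ is not flat. Otherwise put $w_i=s$. Some $f\in I$ has a monomial of weight exactly $1$ which involves a variable other than $y_1,\dots,y_{i-1}$. This gives (3).

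The elements of $\cR_q$ have order at least $q$. By Lemma \ref{inv}, $\mu_j^b=L_jy_b$ has order at least $w_b$ for $b<i$. For $b\ge i$ it has order at least $s$, since it vanishes at $p$. So $L_j-\p/\p\bar y_j$ does not lower orders. As $L_jf\in I$, the function $\p f/\p\bar y_j$ has order at least $1$. Hence the part of $f$ of weight $1$ does not involve $\bar y$.

Our monomial is thus $y^\beta$, with $\beta_l>0$ for some $l\ge i$. Put $x_i=\p_y^{\beta-e_l}f$, where $e_l$ is the $l$-th unit vector. This is a word of weight $w_i$ in fields of levels at most $i$. It has order $w_i$, and its part of weight $w_i$ is free of $\bar y$ and contains a nonzero multiple of $y_l$. We replace $y_l$ by $x_i$ and renumber. The new coordinates are adapted and define the same order function, so the construction continues. It stops with $k\le n$, since the monomial $y^\beta$ cannot exist when $i=n+1$.

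At the end, all monomials in the Taylor series at $p$ of elements of $I$ have $x$-weight at least $1$. Consequently all monomials of a word of weight $q$ have $x$-weight at least $q$.

\emph{Step 2: vanishing on $C$.} Give $\p/\p x_i$ level $i$, and give all other coordinate fields level $k$. Applying these fields to a finite set of generators of $I$, we get finitely many words $g$ of positive weight $q(g)$. Their products generate all the $\cR_q$ with $q>0$. By Step 1, each $g|_C$ is flat at $p$. Put $\rho=\max_g|g|^{1/q(g)}$. The elements of $\cR_q$ are $O(\rho^q)$ near $p$.

For $j>k$ the fields
\[
L_j^C=L_j-\sum_{i\le k}(L_jx_i)\frac{\p}{\p x_i}
\]
are tangent to $C$ and define an almost complex structure on it. By Lemma \ref{inv} they preserve each $\cR_q$. Choose an integer $N$ such that all $N/q(g)$ are integers, and let $h$ be the vector with entries $g^{N/q(g)}$. Then $|L_j^Ch|\le \mathrm{const}\cdot|h|$. By Lemma \ref{UC}, the ideal $\cR_+=\bigcup_{q>0}\cR_q$ vanishes on $C$ near $p$.

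\emph{Step 3: the expansions along $C$.} We show by induction on $m$ that the expansions of the elements of $\cR_+$ lie in $(x)+(\bar x)^m$. Step 2 is the case $m=1$. For $g\in\cR_+$ and $j\le k$,
\[
\frac{\p g}{\p\bar x_j}=L_jg-\sum_{i\le k}(L_jx_i)\frac{\p g}{\p x_i}-\sum_{b>k}\mu_j^b\frac{\p g}{\p y_b}.
\]
The first two terms lie in $\cR_+$, and the fields in the last sum preserve $(x)+(\bar x)^m$. So the left side lies in $(x)+(\bar x)^m$, and therefore $g\in(x)+(\bar x)^{m+1}$.

Thus the expansions of elements of $\cR_+$ lie in $(x)$. If $g\in\cR_q$ and $\alpha\cdot w<q$, then $\p_x^\alpha g\in\cR_+$. It follows that $\cR_q\subset\cF_q$, which gives (2).
\end{proof}

We write $w(I,p)$ for the sequence $(w_1,\dots,w_k)$ completed by zeros. By Lemma \ref{key} it does not depend on the choices. By (3), once $w_1,\dots,w_{i-1}$ are fixed, only finitely many values of $w_i$ exceed a given positive number. Hence in a fixed dimension \emph{there is no infinite strictly increasing chain of such sequences}.

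\subsection{The blowup}
Keep the notation of Proposition \ref{center}. Choose a positive integer $N$ such that all $\omega_i=Nw_i$ are integers. Let $\widetilde Y=\C\times\C^k\times\C^{n-k}$ have coordinates $(t,x',u)$, and put
\[
\pi(t,x',u)=(t^{\omega_1}x_1',\dots,t^{\omega_k}x_k',u).
\]
The charts of the weighted blowup are the slices $Y_l=\{x_l'=1\}$, $1\le l\le k$, which have real dimension $2n$. We use $\pi$ also for the induced map on their disjoint union $Y$. It is a local diffeomorphism off $\{t=0\}$.

\begin{prop}\label{blowup}
Let $e\in Y$ be a point with $\pi(e)=p$.
\begin{enumerate}
\item Near $e$ there is an almost complex structure for which $\pi$ is pseudoholomorphic. The ideals $(t)$ and $I'=t^{-N}\pi^*I$ are stable.
\item A function which is not flat at $p$ pulls back to a function which is not flat at $e$.
\item Either $I'$ is the unit ideal at $e$, or $w(I',e)>w(I,p)$.
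\end{enumerate}
\end{prop}
\begin{proof}
Let $e\in Y_l$. The pullback of a function in $\cF_{w_i}$, resp.\ $\cF_1$, is smoothly divisible by $t^{\omega_i}$, resp.\ $t^N$, by Taylor's formula.

(1) The forms $\theta_b=dy_b-\sum_j\mu_j^bd\bar y_j$ span $\Lambda^{1,0}M$. For $i\le k$ the form $\alpha_i=t^{-\omega_i}\pi^*\sum_j\mu^i_jd\bar y_j$ is smooth. Off $\{t=0\}$, the $\pi^*\theta_b$ have the same span as
\[
dt-\frac t{\omega_l}\alpha_l,\qquad dx_i'-\alpha_i+\frac{\omega_i}{\omega_l}x_i'\alpha_l\quad(i\ne l),\qquad\pi^*\theta_b\quad(b>k).
\]
These forms are smooth, and have the shape $dy'-\mu'd\bar y'$ in the coordinates $y'=(t,x',u)$ of $Y_l$. At $e$, the rows of $\mu'$ belonging to $t$ and $u$ vanish, and so do the columns belonging to $\bar x'$. Thus $\mu'\bar\mu'=0$ at $e$, so the forms and their conjugates are independent. They define the required structure. The first form shows that $(t)$ is stable, and then so is $I'$.

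(2) Collect the terms of the pulled back series by their powers of $t,\bar t,u,\bar u$. Each coefficient is obtained by setting $x_l'=1$ in a polynomial that is weighted homogeneous separately in $x'$ and in $\bar x'$. If this polynomial is nonzero, the coefficient has a nonzero Taylor series at $e$.

(3) Suppose that $I'$ vanishes at $e$. For $f\in I$, the function $f'=t^{-N}\pi^*f$ is smooth on $\widetilde Y$. The local diffeomorphism
\[
Y_l\times\C^*\to\widetilde Y,\qquad((t,x',u),\lambda)\mapsto(\lambda^{-1}t,\lambda^{\omega_1}x_1',\dots,\lambda^{\omega_k}x_k',u)
\]
pulls $f'$ back to $\lambda^Nf'|_{Y_l}$. So the ideal $\tilde I$ generated by the $f'$ on $\widetilde Y$ is dominated at $e$ by a weighting with weights $w(I',e)$. By Lemma \ref{key}, it suffices to find a contact sequence $\tilde x_1,\dots,\tilde x_k$ for $\tilde I$ with weights $w$ and $\tilde x_l(e)\ne0$.

For $g\in\cF_q$, let $g^0$ be the sum of the monomials $x^\alpha$ with $\alpha\cdot w=q$ in its Taylor series at $p$. On the plane $\Pi=\{t=0,u=0\}$ we have $f'=f^0(x')$. For $V$ of level $j$, let $V^0$ be the constant field $\sum(Vx_b)(p)\,\p/\p x_b$, summed over $j\le b\le k$ with $w_b=w_j$. Then $Vg\in\cF_{q-w_j}$ and $(Vg)^0=V^0g^0$. So if $x_i=V_1\cdots V_mf$, then $x_i=V_1^0\cdots V_m^0f^0$.

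We now view the $V^0$ as fields in $x'$, and construct $\tilde x_i$ inductively with $\tilde x_i=x_i'$ on $\Pi$. Choose combinations $\tilde\p_a$ of the $\p/\p x_b'$ with $\tilde\p_a\tilde x_b=\delta_{ab}$ for $a,b<i$. For $V$ of level $j\le i$, put
\[
\tilde V=V^0-\sum_{a<j}(V^0\tilde x_a)\tilde\p_a .
\]
This field kills $\tilde x_1,\dots,\tilde x_{j-1}$ and equals $V^0$ along $\Pi$. Hence $\tilde x_i=\tilde V_1\cdots\tilde V_mf'$ is a word of weight $w_i$ which equals $x_i'$ on $\Pi$. In particular $\tilde x_l(e)=1$.
\end{proof}

For $c\in C$, let $Y(c)$ be the compact set of points $e\in Y$ with $\pi(e)=c$ and all $|x_i'|\le1$. Every neighborhood of $Y(c)$ maps onto a neighborhood of $c$: given $x\ne0$, choose $l$ maximizing $|x_l|^{1/\omega_l}$ and solve $t^{\omega_l}=x_l$.

\begin{lemma}\label{descent}
Let $G$ be a smooth matrix and $f$ a smooth vector near $c\in C$. Suppose that for some $m\ge0$ we have $t^m\pi^*f\in\im\pi^*G$ near each point of $Y(c)$. Then $\varphi f\in\im G$ near $c$ for every function $\varphi$ which is flat on $C$.
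\end{lemma}
\begin{proof}
Choose finitely many local solutions of $(\pi^*G)v_\nu=t^m\pi^*f$, and cutoff functions $\chi_\nu\ge0$ supported in their domains with $\sum\chi_\nu\ge1$ near $Y(c)$. Let $\pi_*$ denote summation over the fibers of $\pi$ off $C$. Put $h=\sum\pi_*\chi_\nu$ and $v=h^{-1}\sum\pi_*(\chi_\nu t^{-m}v_\nu)$. Near $c$ and off $C$ we have $h\ge1$ and $Gv=f$. All derivatives of $v$ are bounded by negative powers of $|x|$. Hence $\varphi v$ extends smoothly across $C$.
\end{proof}

\section{From free resolutions to complex coordinates}\label{integration}
Let $E_1,\dots,E_m$ be pseudoholomorphic bundles, possibly none. Fix frames and adapted coordinates at $p$, and put $\nabla_j=\nabla_{L_j}$. Let $\cH$ be the bundle of first order operators
\[
\sum_bv_b\frac{\p}{\p y_b}+B,\qquad B\in\bigoplus_i\operatorname{End}E_i .
\]
These act on functions through their symbols, and on tensors as derivations. The bundle $\cH$ is closed under commutators and contains the $[\nabla_i,\nabla_j]$. The operators $[\nabla_j,\cdot\,]$ preserve $\cH$ and make it a pseudoholomorphic bundle.

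\begin{prop}\label{integrate}
Let $K\subset\cH$ be a submodule such that $\cL=\bigoplus_j\A\nabla_j\oplus K$ is closed under commutators. Suppose that near $p$ the module $K$ has a finite resolution by free modules of finite rank. Then there are smooth complex coordinates $\zeta$ near $p$ and smooth frames of the $E_i$ such that the operators $\p/\p\bar\zeta_j$, acting on components in these frames, belong to $\cL$.
\end{prop}

The idea is to construct the inverse of $\zeta$ together with the coefficients that express $\p/\p\bar\zeta_j$ in terms of generators of $\cL$. The higher terms of the resolution supply the unknowns needed to close the system.

\begin{proof}
\emph{Step 1: the equations.} On a ball $U$ around $p$ we have a finite free resolution $\cdots\to P_1\to P_0\to\cL$. It is exact on sections over $U$, by partitions of unity. We take the images $X_a$ of the basis of $P_0$ to be the $\nabla_j$ together with generators of $K$. Let $\mathcal C$ be the free graded commutative algebra over $\A(U)$ on the dual bases $\eta^a$ of all the $P_i$, where the dual of $P_i$ has degree $i+1$.

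Every free resolution of a Lie--Rinehart algebra in characteristic zero carries a Lie $\infty$-algebroid structure inducing the given bracket. This is \cite[Theorem 2.8]{LLS} for singular foliations and the existence theorem of \cite[Section 2]{LL} in general. In dual form, it gives a derivation $Q$ of $\mathcal C$ of degree $1$ with $Q^2=0$ such that, for functions $f$ and generators $\eta^c$ of degree $1$,
\begin{equation}\label{CE}
Qf=\sum_a(X_af)\eta^a,\qquad Q\eta^c=-\tfrac12\sum_{a,b}c^c_{ab}\eta^a\eta^b+\sum_\alpha d^c_\alpha\eta^\alpha .
\end{equation}
Here $a,b$ run over the generators of degree $1$ and $\alpha$ over those of degree $2$. The coefficients satisfy $[X_a,X_b]=\sum c^c_{ab}X_c$ and $\sum_cd^c_\alpha X_c=0$.

Write $\eta^{\bar j}$ for the generator dual to $\nabla_j$, and call the remaining generators \emph{free}. Then $Q\bar y_j=\eta^{\bar j}$ and $Q\eta^{\bar j}=0$. We rescale by substituting $\epsilon y$ for $y$ and $\epsilon^{\deg\eta}\eta$ for each generator $\eta$. The resulting derivation $Q_\epsilon$ has coefficients depending smoothly on $\epsilon$ up to $\epsilon=0$, and $Q_\epsilon\bar y_j=\eta^{\bar j}$. Since $\mu(p)=0$, each $Q_0y_b$ is a constant linear combination of free generators, and $Q_0\eta=0$ for all generators $\eta$.

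Let $D\subset\C$ be the unit disk. Our unknown $Z=(\Psi,\xi)$ consists of a map $\Psi:D^n\to\C^n$ and a $(0,\deg\eta^a)$-form $\xi^a$ on $D^n$ for each free generator. It defines a homomorphism $Z^*$ from the rescaled algebra to $(0,*)$-forms by
\[
f\mapsto f\circ\Psi,\qquad\eta^{\bar j}\mapsto\db\,\overline{\Psi_j},\qquad\eta^a\mapsto\xi^a .
\]
We want $\delta:=\db Z^*-Z^*Q_\epsilon$ to vanish. This is a derivation along $Z^*$, and it vanishes on $\bar y_j$ and $\eta^{\bar j}$ by construction. So it is determined by its values on the elements $v$ of the set $\mathcal V$ consisting of the $y_b$ and the free generators.

\emph{Step 2: the function space.} As in \cite{NW}, we use norms with mixed derivatives. Let $\Omega$ be the Hilbert tensor product of $n$ copies of the complex $H^3(D)\oplus H^2(D)d\bar\zeta$, where $H^s$ denotes the $L^2$ Sobolev space. It is a space of $(0,*)$-forms on $D^n$ on which $\db$ is bounded.

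When a product is differentiated, in each variable all but at most one of the factors have two derivatives to spare, and $H^2(D)\subset C^0(\bar D)$. It follows that the wedge product is bounded on $\Omega$, and that composition with a smooth function is a smooth operation on the degree zero part $\Omega^0$. Also $\Omega^0\subset C^1(\bar D^n)$.

The Cauchy transform $T:H^2(D)d\bar\zeta\to H^3(D)$ is a bounded right inverse of $\db$. Let $H=1-T\db$ on functions and $H=0$ on $1$-forms. With the usual signs, the bounded operator
\[
\mathbf T=\sum_jH\otimes\dots\otimes H\otimes \underset{(j)}{T}\otimes1\otimes\dots\otimes1
\]
satisfies $\db\mathbf T+\mathbf T\db=1$ on forms of positive degree.

\emph{Step 3: solving the equations.} Consider the system
\begin{equation}\label{fixed}
Z^*v=h_v+\mathbf TZ^*Q_\epsilon v\qquad(v\in\mathcal V),
\end{equation}
where $h_{y_b}=\zeta_b$ and $h_v=0$ for the free generators. For $\epsilon=0$ it has the solution $\Psi=\mathrm{id}$, $\xi=0$. The derivative of the right side in $Z$ is then nilpotent, since it only maps $\xi$-components to $\Psi$-components. The implicit function theorem gives a solution in $\Omega$ for small $\epsilon$.

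Apply $\db$ to \eqref{fixed}. Since $Q_\epsilon^2=0$, we get
\[
\delta(v)=-\mathbf T\db Z^*Q_\epsilon v=-\mathbf T\,\delta(Q_\epsilon v).
\]
The right side is a bounded linear function of $(\delta(v))_{v\in\mathcal V}$. This linear map depends continuously on $\epsilon$ and is nilpotent for $\epsilon=0$. Hence $\delta=0$ for small $\epsilon$.

\emph{Step 4: smoothness.} Let $g$ be an element of $\operatorname{Aut}(D)^n$ near the identity. Then $g^*Z$ solves \eqref{fixed} with $h_v$ replaced by $g^*h_v$ and $\mathbf T$ by $\mathbf T_g=g^*\mathbf T(g^{-1})^*$. In one variable, $T\alpha$ is the solution of $\db f=1_D\alpha$ on the Riemann sphere which vanishes at $\infty$. Therefore
\[
g^*T(g^{-1})^*\alpha=T\alpha-(T\alpha)(g^{-1}(\infty)),
\]
and $\mathbf T_g$ depends smoothly on $g$ in the operator norm.

The implicit function theorem with parameters $(\epsilon,g)$ gives a smooth family of solutions. Since $g\mapsto g^*Z$ is continuous, local uniqueness shows that it coincides with this family, for $g$ in a neighborhood of the identity independent of $\epsilon$. Evaluating at $0\in D^n$, we see that $Z$ is smooth on a fixed neighborhood of $0$. As $\epsilon\to0$, $\Psi$ tends to the identity in $C^1$. So for small $\epsilon>0$ the map $\epsilon\Psi$ is a diffeomorphism from a neighborhood of $0$ onto a neighborhood of $p$. Its inverse is our coordinate system $\zeta$.

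\emph{Step 5: the frames.} Undo the rescaling, and write $\sum_j\xi^a_jd\bar\zeta_j$ for the image of each generator $\eta^a$ of degree $1$, including the $\eta^{\bar j}$. Put $D_j=\sum_a\xi_j^aX_a\in\cL$. By $\delta=0$ and the first formula in \eqref{CE}, the symbol of $D_j$ is $\p/\p\bar\zeta_j$. By the second formula,
\[
[D_i,D_j]=\sum_c\Big(\frac{\p\xi^c_j}{\p\bar\zeta_i}-\frac{\p\xi^c_i}{\p\bar\zeta_j}+\sum_{a,b}c^c_{ab}\xi_i^a\xi_j^b\Big)X_c
\]
is a combination of the operators $\sum_cd^c_\alpha X_c=0$. So the $D_j$ commute. The Koszul--Malgrange theorem \cite{KM} gives frames of the $E_i$ killed by all $D_j$.
\end{proof}

\section{Coherence}\label{coh}
We prove Theorems \ref{coherence} and \ref{main} together, by induction on $n$. They are trivial for $n=0$. Every stable submodule is locally the image of a pseudoholomorphic bundle map: choose generators, and lift the connection to the free module on them. So Theorem \ref{coherence} applies to any matrix whose image is stable.

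\subsection{Consequences in a fixed dimension}
\begin{lemma}\label{nakayama}
Assume Theorem \ref{coherence}(1) in dimension $2n$.
\begin{enumerate}
\item Every formal solution of $Gv=0$ at $p$ is the Taylor series of a smooth solution.
\item Let $\cS'$ be stable and let $\cS\subset\cS'$ be any submodule. If their Taylor series at $p$ generate the same formal module, then $\cS=\cS'$ near $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $f\in\im G$ is flat at $p$, write $f=\varphi f'$ as in \eqref{tougeron}. Then $f'\in\im G$ by assumption, so $f=G(\varphi v')$ with $\varphi$ flat at $p$.

For (1), take a smooth $v$ with the given series and apply this to $f=Gv$. Then $v-\varphi v'$ is the required solution. For (2), an element of $\cS'_p$ differs from an element of $\cS_p$ by a flat element of $\cS_p'$. Hence $\cS'_p=\cS_p+\mathfrak m\cS'_p$, where $\mathfrak m$ is the maximal ideal of $\A_p$, and Nakayama's lemma applies.
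\end{proof}

Call an $\A$-module with a connection \emph{coherent} if it is locally finitely presented. Locally, it is the quotient of a pseudoholomorphic bundle by a stable submodule.

\begin{lemma}\label{conseq}
Assume Theorem \ref{coherence} in dimension $2n$. Then the following hold in that dimension.
\begin{enumerate}
\item Every stable submodule locally has a finite resolution by free modules of finite rank.
\item Theorem \ref{main} holds.
\item Kernels and cokernels of connection preserving maps between coherent modules are coherent. A coherent module $X$ has $\operatorname{Tor}_i(X_c,\hat\A_c)=0$ for all $i>0$ and all points $c$. A section of $X$ which vanishes in every $X_c\otimes\hat\A_c$ is zero.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Choose generators whose Taylor series at $p$ minimally generate the formal module. They generate near $p$ by Lemma \ref{nakayama}(2). Their relations form a stable submodule, so we can repeat the process. By Lemma \ref{nakayama}(1), the resulting complex stays exact after tensoring with any $\hat\A_c$. At $p$ it gives a minimal resolution over the regular local ring $\hat\A_p$, so it stops.

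(2) Let $K$ be the kernel of the map $X\mapsto(X\tau_1,\dots,X\tau_l)$ on $\cH$. This map is pseudoholomorphic, because $\nabla_j(X\tau)=[\nabla_j,X]\tau$. So $K$ is stable and has a finite free resolution. The module $\bigoplus\A\nabla_j\oplus K$ consists of all operators in $\bigoplus\A\nabla_j\oplus\cH$ which kill the $\tau_i$. It is therefore closed under commutators, and Proposition \ref{integrate} applies.

(3) The claim on cokernels is clear. Lift a map $E/\cS\to E'/\cS'$ to a matrix $\phi:E\to E'$. The module $\phi(E)+\cS'$ is stable, so the relations among its generators are finitely generated. Hence $\phi^{-1}(\cS')$ is finitely generated. It is also invariant, so it is finitely presented. Therefore the kernel $\phi^{-1}(\cS')/\cS$ is coherent. The vanishing of $\operatorname{Tor}$ follows from the proof of (1), and the last claim is Theorem \ref{coherence}(1).
\end{proof}

It remains to prove Theorem \ref{coherence} in dimension $2n$. From now on we assume it, and thus also Theorem \ref{main}, in all smaller dimensions.

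\subsection{Expansions along the center}
Let $y=(x,u)$ and $C=\{x=0\}$ be as in Proposition \ref{center}. Let $R$ be the sheaf of smooth functions on $C$. Let $\cW=R[[x,\bar x]]$ be the sheaf of Taylor expansions along $C$. The only property of $C$ used in this subsection is that $L_jx_i$ lies in the ideal $(x)$ of $\cW$. We trivialize $E$ and $E'$ near $p$.

\begin{prop}\label{whitney}
Let $G:E\to E'$ be pseudoholomorphic. There is a neighborhood $U$ of $p$ in $C$ with the following properties.
\begin{enumerate}
\item Over any open subset of $U$, a section of $E'\otimes\cW$ which lies formally in $\im G$ at every point lies in $G(E\otimes\cW)$.
\item The kernel of $G$ on $E\otimes\cW$ is generated by finitely many sections over $U$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: removing $\bar x$.} Put $S=\cW/(\bar x)=R[[x]]$. The derivation $\mathsf e=\sum_{j\le k}\bar x_jL_j$ preserves the powers of $(\bar x)$, and acts on $(\bar x)^m/(\bar x)^{m+1}$ as multiplication by $m$. Hence each element of $S$ has a unique lift to $\cW$ killed by $\mathsf e$. This identifies $S$ with $\ker\mathsf e$, and $\cW$ with $S[[\bar x]]$.

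In the same way, $E\otimes\cW$ and $E'\otimes\cW$ have frames killed by $\nabla_{\mathsf e}$. In these frames $G$ has entries in $\ker\mathsf e$. So it acts on each coefficient of a series in $\bar x$ by the matrix $G_0=G\bmod(\bar x)$. These identifications are given order by order by differential operators, so they are compatible with taking Taylor series at points of $C$. Thus it suffices to prove (1) and (2) for
\[
G_0:E\otimes S\to E'\otimes S .
\]

For $j>k$ the operators $\nabla_j$ preserve both $(\bar x)$ and $(x)$. They therefore act on these two modules, preserve the $(x)$-adic filtrations, and commute with $G_0$. They make $N^*=(x)/(x)^2$ and
\[
\gr^qE'=E'|_C\otimes\operatorname{Sym}^qN^*
\]
into pseudoholomorphic bundles over $C$, for the structure defined by the $L_j^C$.

\emph{Step 2: finite order.} Consider the abelian category of sheaves of $R$-modules equipped with additive operators $\nabla_j$, $j>k$. Its morphisms are the $R$-linear maps commuting with these operators. Call an object \emph{good} if it is a finite iterated extension of coherent modules on $C$.

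Kernels and cokernels of morphisms between good objects are good. Indeed, by the snake lemma and induction on the length of the source, we may assume that the source is coherent. By induction on the length of the target we may assume the same for the target, and then Lemma \ref{conseq}(3) applies. That lemma also shows that a good object is finitely presented, and that a section of it which vanishes formally at every point is zero. The latter property passes to extensions because the groups $\operatorname{Tor}_i$ vanish.

The truncations of $E\otimes S$ and $E'\otimes S$ modulo $(x)^q$ are good. Hence so are
\[
X_q=E'\otimes S\big/\big(\im G_0+(x)^qE'\big)\qquad\text{and}\qquad\cI_q=\ker(\gr^qE'\to X_{q+1}).
\]
Thus $\cI_q$ is a stable submodule of $\gr^qE'$. It consists of the degree $q$ parts of those elements of $\im G_0$ which have order at least $q$. The sum $\cI=\bigoplus_q\cI_q$ is a graded module over $\operatorname{Sym}N^*$.

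\emph{Step 3: $\cI$ is finitely generated near $p$.} The ring $\hat R_p[x]$ is Noetherian. So there is a $q_0$ such that the submodule $\cI'$ generated by the $\cI_q$ with $q\le q_0$ has the same formal completion at $p$ as $\cI$, in every degree. By Lemma \ref{nakayama}(2), $\cI'_q=\cI_q$ on a neighborhood of $p$ depending on $q$. We must find one neighborhood for all $q$.

Apply Theorem \ref{main} on $C$ to bundle maps with images $\cI_q$, $q\le q_0$. We get coordinates on $C$ and frames of $E'|_C$ and $N^*$ in which $\cI'$ is generated by homogeneous vectors $\gamma_1,\dots,\gamma_r$ with holomorphic coefficients. We keep the letter $x$ for the new frame of $N^*$. Let $B$ be a closed polydisk around $p$ in this chart, near which these data are defined. The ring $\cO(B)$ of holomorphic germs along $B$ is Noetherian \cite{Fr}, and the local rings $\cO_c$ are flat over it.

The quotient of the free $\cO(B)[x]$-module by the $\gamma_i$ has a finite graded filtration whose quotients are shifts of graded domains $\cO(B)[x]/\mathfrak P_i$. Put $\mathfrak p_i=\mathfrak P_i\cap\cO(B)$. A graded piece of such a domain is finite and torsion free over $\cO(B)/\mathfrak p_i$, so it embeds in a free $\cO(B)/\mathfrak p_i$-module. Consequently the associated subvarieties of the analytic sheaves underlying
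\[
\mathcal Q_q=\gr^qE'/\cI_q',\qquad q\ge0,
\]
are among those of the finitely many sheaves $\cO/\mathfrak p_i\cO$. These form a locally finite family in the interior of $B$. Choose a neighborhood $U$ of $p$ which meets only the members passing through $p$.

For a coherent module $X$ on $C$, let $\Sigma_j(X)$ be the set of points $c$ at which $X_c\otimes\hat R_c$ has an associated prime of dimension $n-k+j$. This definition uses no chart. In any chart where $X$ is obtained from an analytic sheaf by tensoring with $R$, the set $\Sigma_j(X)$ is the union of the $j$-dimensional associated subvarieties of that sheaf.

Let $\mathcal T_q=\cI_q/\cI'_q\subset\mathcal Q_q$. Near any point of the interior of $B$, Theorem \ref{main} gives a second chart in which both $\cI_q$ and $\cI'_q$ have holomorphic generators. In that chart, $\Sigma_j(\mathcal T_q)$ is a union of irreducible components of $\Sigma_j(\mathcal Q_q)$. An analytic set is locally irreducible wherever it is a smooth submanifold. So $\Sigma_j(\mathcal T_q)$ meets the smooth part of $\Sigma_j(\mathcal Q_q)$ in an open and closed subset, and is the closure of that subset. Back in the first chart, this says that $\Sigma_j(\mathcal T_q)$ is a union of global irreducible components of $\Sigma_j(\mathcal Q_q)$.

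None of these components contains $p$, because $\mathcal T_q$ vanishes near $p$. So none of them meets $U$. By Nakayama's lemma $\mathcal T_q=0$ on $U$, for every $q$.

Thus the $\gamma_i$ generate $\cI$ over $U$. Their relations over $\cO(B)[x]$ are generated by finitely many homogeneous vectors $\sigma$. By flatness, the same $\sigma$ generate their relations over $R[x]$.

\emph{Step 4: division.} Let $d_i=\deg\gamma_i$. Choose $g_i=G_0v_i$ over $U$ with lowest order part $\gamma_i$. Let $f$ be a section over an open subset of $U$ which lies formally in $\im G_0$ at every point. By Step 2 its class in every $X_q$ is zero. If $f$ has order at least $q$, its part of degree $q$ therefore lies in $\cI_q$. We cancel it by a combination of the $g_i$ with coefficients of degree $q-d_i$, and repeat. The process converges in $S$ and gives
\[
f=\sum a_ig_i,\qquad\ord a_i\ge q-d_i .
\]
This proves (1).

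Applying this to $\sum\sigma_ig_i$, we correct each $\sigma$ by terms of higher order to a relation $\tilde\sigma$ among the $g_i$. The lowest order part of any relation among the $g_i$ is a relation among the $\gamma_i$. So the $\tilde\sigma$ generate all relations among the $g_i$, again by successive approximation. Let $g$ and $V$ be the matrices with columns $g_i$ and $v_i$. Then $g=G_0V$, and division gives a matrix $A$ with $G_0=gA$. The kernel of $G_0$ is generated by the $V\tilde\sigma$ and the columns of $1-VA$. This proves (2).
\end{proof}

\subsection{The induction on weights}
The minors of $G$ of a given size are the components of an exterior power of $G$, so they generate a stable ideal. Let $r$ be the largest size for which this ideal is not flat at $p$. By Lemma \ref{UC}, all larger minors vanish near $p$.

A \emph{factorization} of $G$ at $p$ is an expression of the ideal of $r\times r$ minors as $\Delta I$, where $(\Delta)$ and $I$ are stable. One always exists, with $\Delta=1$. Suppose $I$ is not the unit ideal, and let $\pi$ be the blowup attached to $I$. By Proposition \ref{blowup}, at each point $e$ over $p$ the map $\pi^*G$ has the factorization $(t^N\pi^*\Delta)\,I'$. Here either $I'$ is the unit ideal or $w(I',e)>w(I,p)$.

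There are no infinite increasing chains of weights. So to prove a statement about all germs $G$ in dimension $2n$, it is enough to do two things: prove it when $I$ is the unit ideal, and deduce it for $G$ at $p$ from the same statement for $\pi^*G$ at all points over $p$. We use this principle twice, first for part (1) of Theorem \ref{coherence} and then for part (2).

\begin{lemma}\label{base}
If $I$ is the unit ideal, both parts of Theorem \ref{coherence} hold near $p$.
\end{lemma}
\begin{proof}
The set $\{\Delta\ne0\}$ is dense near $p$, and one of the $r\times r$ minors is $\Delta$ times a unit. After reordering, we may assume it is the determinant of the upper left block $G_{11}$. Write $G=(G_1,G_2)$, where $G_1$ has $r$ columns. By Cramer's rule $G_2=G_1A$, where the entries of $A$ are quotients of minors by $\det G_{11}$ and hence smooth. So $\ker G=\{(-Av,v)\}$ is free, and $\im G=\im G_1$.

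Suppose $f$ lies formally in $\im G_1$ at every point, and let $f_1$ consist of its first $r$ entries. By Lemma \ref{division}, $v=G_{11}^{-1}f_1$ is smooth. We have $G_1v=f$ where $\Delta\ne0$, hence everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coherence}(1)]
Let $f$ lie formally in $\im G$ at all points near $p$. By Proposition \ref{whitney}(1) and Borel's theorem, we can subtract an element of $\im G$ and assume that $f$ is flat on $C$. Write $f=\varphi f'$ as in \eqref{tougeron}. Then $f'$ lies formally in $\im G$ at every point, so $\pi^*f'$ lies formally in $\im\pi^*G$ at every point. By induction, $\pi^*f'\in\im\pi^*G$ near each point of $Y(p)$. Lemma \ref{descent} gives $f=\varphi f'\in\im G$ near $p$.
\end{proof}

Lemma \ref{nakayama} is now available in dimension $2n$.

\begin{proof}[Proof of Theorem \ref{coherence}(2)]
Choose finitely many smooth sections $\kappa_i$ of $E$ whose expansions along $C$ generate the kernel in Proposition \ref{whitney}(2). Each $G\kappa_i$ is flat on $C$. By \eqref{tougeron} and part (1), it equals $G(\varphi v)$ with $\varphi$ flat on $C$. Subtracting $\varphi v$, we may assume $G\kappa_i=0$ near $p$. Let $\cS$ be the module generated by the $\kappa_i$. At each point of $C$ near $p$,
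\begin{equation}\label{almost}
\ker G=\cS+\{v\in\ker G: v\text{ is flat on }C\}.
\end{equation}
We will show that $\cS=\ker G$ near $p$.

Fix $e\in Y(p)$. By induction $\tilde K=\ker\pi^*G$ is finitely generated near $e$, hence stable. We claim that for some $m$
\begin{equation}\label{claim}
t^m\tilde K\subset\pi^*\cS\quad\text{near }e,
\end{equation}
where $\pi^*\cS$ is the module generated by the $\pi^*\kappa_i$.

We first prove this formally. By \eqref{almost} and Lemma \ref{nakayama}(1), the $\kappa_i$ generate the formal kernel of $G$ at $p$. The map $\pi$ is polynomial in the coordinates and their conjugates, and as such is \'etale off $\{t\bar t=0\}$. Since completion of a Noetherian local ring is flat, $\hat\A_e[1/t\bar t]$ is flat over $\hat\A_p$. Hence the quotient of the formal kernel of $\pi^*G$ at $e$ by the span of the $\pi^*\kappa_i$ is killed by some $t^m\bar t^m$.

By \eqref{almost} applied to $\nabla_L\kappa_i$, this formal span is invariant under the connection. So the annihilator of the quotient is invariant under $(0,1)$-fields. By the proof of Proposition \ref{blowup}(1), there is such a field $L$ with $L\bar t=1$ and $Lt\in(t)$. Applying it $m$ times shows that $t^m$ lies in the annihilator.

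Now consider $\cS'=\pi^*\cS+t^m\tilde K$. It is finitely generated. An element of $\ker G$ which is flat on $C$ pulls back into $t^m\tilde K$, so \eqref{almost} shows that $\cS'$ is stable. It has the same formal completion at $e$ as $\pi^*\cS$. Lemma \ref{nakayama}(2) gives \eqref{claim}.

By compactness, \eqref{claim} holds with a single $m$ on a neighborhood of $Y(p)$. The image of this neighborhood contains all points near $p$. Since $\pi$ is a local diffeomorphism off $\{t=0\}$, we get $\cS=\ker G$ near $p$ and off $C$.

Finally, let $c\in C$ be near $p$, and let $v\in\ker G$ be a germ at $c$ which is flat on $C$. Write $v=\varphi v'$ as in \eqref{tougeron}. Then $v'\in\ker G$, so $t^m\pi^*v'\in\pi^*\cS$ near $Y(c)$. Lemma \ref{descent}, applied to the matrix with columns $\kappa_i$, gives $v\in\cS$. By \eqref{almost} we conclude that $\cS=\ker G$ at $c$.
\end{proof}

This completes the induction on $n$. Theorems \ref{coherence} and \ref{main} are proved.

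\section{Zero loci, singularity subsets and involutive systems}\label{app}
\subsection{Zero loci and singularity subsets}
\begin{proof}[Proof of Corollary \ref{loci}]
In each case $Z$ is the zero set of a stable ideal $I$. The components of a pseudoholomorphic section generate a stable ideal, and stable ideals pull back to stable ideals. For (2), give $\Lambda^{1,0}$ the connection defined by the $(1,1)$-part of $d$. Pullback by a pseudoholomorphic map preserves types and commutes with $d$. So the transpose of the differential is a pseudoholomorphic bundle map, and its minors of a given size generate a stable ideal.

Locally $I$ is the image of a pseudoholomorphic bundle map. By Theorem \ref{main} there are coordinates $\zeta$ in which $I=\A I_0$ for a holomorphic ideal $I_0$. This proves the first assertion.

A complex analytic set has a canonical Whitney stratification by complex submanifolds \cite{Wh, GWPL}. It is obtained by successively removing the points where smoothness or Whitney's conditions fail, so it is invariant under ambient diffeomorphisms. The local stratifications therefore agree on overlaps. Whitney stratified sets are triangulable \cite{Go}.

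It remains to see that each stratum $\Sigma$ is almost complex. By flatness, the complex vector fields preserving $I$ are generated by the $\p/\p\bar\zeta_j$ and the holomorphic vector fields preserving $I_0$. The flows of the latter preserve $Z$, so these fields are tangent to $\Sigma$. Since $I$ is stable, every field of type $(0,1)$ for $J$ is such a combination. Hence a $\zeta$-linear covector which vanishes on $T\Sigma$ also vanishes on $T^{0,1}_JM$, that is, it is $J$-linear. So $T\Sigma$ is the common kernel of $J$-linear covectors, and is $J$-invariant.
\end{proof}

\subsection{Pseudoholomorphic functions}
\begin{proof}[Proof of Theorem \ref{functions}]
Take $\cH$ with no bundles $E_i$. For a $J$-holomorphic germ $f$, the restriction $df|_\cH$ is a pseudoholomorphic section of $\cH^*$, because $L_j(Xf)=[L_j,X]f$. Choose germs $f_1,\dots,f_l$ such that the Taylor series of the $df_i|_\cH$ generate the formal module spanned by all these sections.

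Let $f$ be any $J$-holomorphic germ. Lemma \ref{nakayama}(2) shows that $df|_\cH$ is a smooth combination of the $df_i|_\cH$ near $p$. All these differentials vanish on $T^{0,1}M$, so
\begin{equation}\label{span}
df\in\sum_i\A\,df_i .
\end{equation}

By Theorem \ref{main}, choose coordinates $\zeta$ in which the $f_i$ are holomorphic. Let the $V_a$ generate the coherent analytic sheaf of holomorphic vector fields killing all $f_i$. By \eqref{span}, every $J$-holomorphic germ is holomorphic in $\zeta$ and is killed by the $V_a$. Conversely, each $L_j$ kills the $f_i$, so by flatness it is a smooth combination of the $\p/\p\bar\zeta_b$ and the $V_a$. A holomorphic germ killed by the $V_a$ is therefore $J$-holomorphic.
\end{proof}

\subsection{Involutive systems of variable rank}
\begin{proof}[Proof of Theorem \ref{frobenius}]
Let $\Lambda$ be the space of values of $\cL$ at $p$. Then $\Lambda\cap\bar\Lambda$ is the complexification of a real subspace of even dimension. Choose a complex structure on this subspace, and add to its $(0,1)$-part a complement of $\Lambda\cap\bar\Lambda$ in $\Lambda$. The result is an $n$-dimensional subspace of $\Lambda$ transverse to its conjugate. Extending a basis to sections of $\cL$, we get an almost complex structure near $p$ with $T^{0,1}M\subset\cL$.

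Then $\cL=T^{0,1}M\oplus K$ with $K=\cL\cap\cH$, and $K$ is stable. By Lemma \ref{conseq}(1) and Proposition \ref{integrate}, there are coordinates $\zeta$ with $\p/\p\bar\zeta_j\in\cL$ for all $j$.

Let $K'$ be the module of elements of $\cL$ of the form $\sum v_b\,\p/\p\zeta_b$. It is a stable submodule of the holomorphic tangent bundle of the chart $\zeta$. Its connection satisfies $\db^2=0$, and it has a finite free resolution by Lemma \ref{conseq}(1). By Pali's theorem \cite{Pa}, the holomorphic sections of such a module form a coherent analytic sheaf and generate the module. Hence $K'$ is generated near $p$ by finitely many holomorphic vector fields. These and the $\p/\p\bar\zeta_j$ generate $\cL$.
\end{proof}

\end{document}
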